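# Homological stability for classical groups: slope one, and slope two-thirds at the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that general linear, symplectic, split orthogonal and hyperbolic unitary groups over any ring of finite (unitary) stable rank have homological stability of slope 1 after inverting 2. The same holds integrally under a mild condition on units. Without that condition we prove integral slope 2/3, and we show that 2/3 is optimal when the ring maps onto $\mathbb F_2$ compatibly with any involution. We also double the slope of the known connectivity range for the poset of isotropic unimodular sequences.

## 1. Introduction

Throughout, $G_n$ is one of the following sequences of groups.

* **Linear case.** $G_n=\mathrm{GL}_n(R)$, where $R$ is any ring of finite stable rank $s$. Put $c=s-1$.
* **Unitary case.** $G_n=\mathrm U^\epsilon_{2n}(R,\Lambda)$, the hyperbolic unitary group of a form ring of finite unitary stable rank $s$, as in [MK2]. This includes $\mathrm O_{n,n}(R)$ and $\mathrm{Sp}_{2n}(R)$. For $\mathrm{Sp}_{2n}(R)$ one may take $s=\mathrm{sr}(R)$. Put $c=3s$.

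For $\mathrm{GL}_n$ and $\mathrm{Sp}_{2n}$ over a Euclidean domain one may take $c=0$ instead. Stability *of slope $\lambda$* means that $H_d(G_n,G_{n-1})=0$ for $d<\lambda n-\text{const}$.

### Previous results

In this generality, slope 1/2 is due to van der Kallen [vdK] in the linear case and to Mirzaii and van der Kallen [MK1, MK2] in the unitary case. Sierra and Wahl [SW] obtained slope 2/3 for symplectic groups. To my knowledge these are the best general results, also with $\mathbb Z[\frac12]$ coefficients. The ranges of [vdK] and [SW] are quoted as the best known even for Dedekind domains in [Wa] and [MPP].

More is known for special rings.

* Slope 1 holds for fields other than $\mathbb F_2$ (Quillen; Sprehn–Wahl [SpW]), for $\mathrm{GL}_n$ over rings with many units [NS], and for unitary groups over local rings with infinite residue field [Mi]. Over these local rings $\mathrm{Sp}_{2n}$ has slope 2 [Sch].
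* With $\mathbb Z[\frac12]$ coefficients, $\mathrm{GL}_n$ has slope 1 over $\mathbb Z$ [KMP], and over Euclidean domains, rings of stable rank one and certain arithmetic rings [BMS].
* Integrally, $\mathrm{GL}_n$ has slope 2/3 over $\mathbb F_2$ [GKRW] and over certain Euclidean domains [KMP]. Wang [Wa] showed that $\mathrm{GL}_n$ of a Dedekind domain with quotient $\mathbb F_2$ cannot have larger slope.

### New results

Say that $R$ has *enough units* if the elements $u-1$, for $u\in R^\times$, generate $R$ both as a left ideal and as a right ideal. Examples are rings containing $\frac12$, algebras over a field other than $\mathbb F_2$, and local rings with residue field other than $\mathbb F_2$.

**Theorem A.** $H_d(G_n,G_{n-1};\mathbb Z[\frac12])=0$ for $d<n-c$. If $R$ has enough units, the same holds with $\mathbb Z$ coefficients.

In particular
$$H_d(\mathrm{GL}_n(R),\mathrm{GL}_{n-1}(R);\mathbb Z[\tfrac12])=0\quad\text{for } d\le n-\mathrm{sr}(R),$$
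$$H_d(\mathrm{Sp}_{2n}(\mathbb Z),\mathrm{Sp}_{2n-2}(\mathbb Z);\mathbb Z[\tfrac12])=0\quad\text{for } d<n.$$

**Theorem B.** With no condition on units, $H_d(G_n,G_{n-1};\mathbb Z)=0$ for $d<\frac23(n-c)-2$.

**Theorem C.** Suppose there is a ring homomorphism $R\to\mathbb F_2$, invariant under the involution in the unitary case. Then for infinitely many $n$ there is a $d\le\frac23n$ with $H_d(G_n,G_{n-1};\mathbb F_2)\neq0$.

For such rings the optimal integral slope is therefore exactly 2/3. In particular the Sierra–Wahl slope is optimal for $\mathrm{Sp}_{2n}(\mathbb Z)$ and $\mathrm{Sp}_{2n}(\mathbb F_2)$. The slopes for general rings are now as follows.

| Groups | Previously | Here, over $\mathbb Z$ | Here, over $\mathbb Z[\frac12]$ or with enough units |
|---|---|---|---|
| general linear | 1/2 | 2/3 (optimal) | 1 |
| orthogonal, unitary | 1/2 | 2/3 (optimal) | 1 |
| symplectic | 2/3 | 2/3 (optimal) | 1 |

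The slope in Theorem A cannot be raised for $\mathrm{GL}_n(\mathbb R)$ or $\mathrm O_{n,n}(\mathbb R)$, as the $n$-th Stiefel–Whitney class shows. I do not claim that it is optimal for symplectic groups.

The unitary case needs a stronger form of the connectivity theorem of [MK1, MK2], whose bound is $\lfloor (n-s-2)/2\rfloor$.

**Theorem D.** The poset $\mathcal{IU}(R^{2n})$ of isotropic unimodular sequences is $(n-3s-2)$-connected.

Mirzaii [Mi, §2] predicted this slope, with a better constant, for rings without finite quotients.

### Method

The main tool (§4) filters the bar complex of $G_n$ by the largest set of coordinates on which a simplex is triangular. Each layer combines a highly connected complex of frames with a union of triangular groups. The homology of that union is bounded by counting the edges of a graph.

Unions of triangular groups go back to Volodin and Suslin [Su], and the use of diagonal matrices to Quillen. Section 3 combines the nerve argument of [MK1] with a Solomon–Tits contraction. Section 5 uses the degeneration trick of [NS]. Section 7 follows the Hopf algebra method of Randal-Williams [RW] and Wang [Wa].

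## 2. Conventions and quoted results

Modules are right modules. For a finite set $T$, let $V_T$ be free on the $e_i$, $i\in T$, in the linear case. In the unitary case let $V_T$ be the hyperbolic module on the pairs $e_i,f_i$. It has a hermitian form $h$, linear in the second variable, and a quadratic form $q$, with $h(e_i,f_i)=1$ and $q(e_i)=q(f_i)=0$. Isomorphisms are then required to preserve $h$ and $q$, and a submodule is *isotropic* if both vanish on it. We write $V_n=V_{\{1,\dots,n\}}$, so that $G_n=\mathrm{Aut}(V_n)$.

A sequence of vectors is *unimodular* if it is a basis of a free direct summand. Free submodules or sets of vectors are *independent* if concatenating their bases gives a unimodular sequence. A complex is *$d$-acyclic* if $\tilde H_i=0$ for $-1\le i\le d$.

Since $\mathrm{sr}(R)\le s$, ranks of free modules are well defined, and stably free modules of rank at least $s$ are free. We also use the following results.

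**(K)** [vdK, Theorem 2.6]. Let $v_1,\dots,v_k$ be unimodular in a finitely generated projective module. Let $\Pi$ be either a free summand of rank $t$, or a coset $y_0+\langle y_1,\dots,y_t\rangle$ with $(y_0,\dots,y_t)$ unimodular. Then the complex of finite subsets of $\Pi$ that are independent of $v_1,\dots,v_k$ is $(t-s-k-1)$-acyclic. The same holds for ordered sequences, and the unordered version is a retract of the ordered one.

**(T)** [MK2, §6], or [MK1, Lemmas 5.3 and 5.5] for symplectic groups. In the unitary case let $n\ge s+k$. Then $G_n$ is transitive on isotropic unimodular sequences of length $k$, and on sequences of $k$ mutually orthogonal hyperbolic pairs. Every unimodular sequence of length $k$ lies in the span of the first $k$ pairs of some hyperbolic basis.

**(M)** [BLVZ]. The chessboard complex with $p$ rows and at least $2p-1$ columns is $(p-2)$-connected. The complex of matchings on $t$ points is $(\lfloor (t+1)/3\rfloor-2)$-connected.

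Let $J_n$ be the simplicial complex whose simplices are the $G_n$-translates of subsets of $\{e_1,\dots,e_n\}$. Sections 4–6 use the stable rank only through the following statement.

**Proposition 2.1.** The link of every simplex $\sigma$ of $J_n$, including $\sigma=\varnothing$, is $(n-|\sigma|-c-2)$-acyclic.

For Euclidean domains and $c=0$ this is Maazen's theorem for $\mathrm{GL}_n$ and [KL, Proposition 1.2] for $\mathrm{Sp}_{2n}$; see [KL] for both. The unitary case is proved in §3.

*Proof in the linear case.* By (K) the statement holds for the complex of all unimodular sets. It concerns only simplices with at most $p=n-s+1$ vertices, and those with fewer than $p$ vertices lie in $J_n$.

A unimodular set $\tau$ of size $p$ can be moved to $\{e_1,\dots,e_{p-1},v\}$. The last $s$ coordinates of $v$ form a unimodular vector, so we can also arrange that its first $p-1$ coordinates equal 1. Then $\tau'\cup\{e_p\}\in J_n$ for every proper subset $\tau'\subset\tau$.

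In a chain that fills a cycle in the link of $\sigma$, we may therefore replace each simplex $\tau\setminus\sigma$ with $\tau\notin J_n$ by the corresponding cone on its boundary. ∎

## 3. Isotropic frames

This section concerns the unitary case.

### 3.1. Two formal lemmas

Let $P$ be a poset with a strictly increasing function $\dim:P\to\mathbb N$. A *$P$-complex* is an augmented complex $C$ of free abelian groups with
$$C_j=\bigoplus_{\dim p=j}C(p),\qquad \partial C(p)\subset\bigoplus_{p'<p}C(p').$$
Simplicial chains are an example.

Suppose $D^p$, for $p\in P$, are subcomplexes of an augmented free complex $D$, with $D^p\subset D^{p'}$ whenever $p'\le p$. Then $Z=\bigoplus_pC(p)\otimes D^p$ is a subcomplex of $C\otimes D$. The augmentation of $D$ gives a projection $\pi:Z\to C$, whose *fibres* we call the $D^p$.

**Lemma 3.1.**

(a) If every $D^p$ is $(d-\dim p-1)$-acyclic, then $\pi$ is onto on $\tilde H_i$ for $i\le d$.

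(b) Suppose $C$ is $d$-acyclic and $D^p$ is $(d-\dim p)$-acyclic whenever $\dim p\ge1$. For $d\ge0$, the group $\tilde H_d(Z)$ is generated by the images of $C(p)\otimes\tilde H_d(D^p)$ with $\dim p=0$. If these $D^p$ are also $d$-acyclic, then $Z$ is $d$-acyclic.

*Proof.* Filter the mapping cone of $\pi$ by $\dim p$. In total degree $i+1$ the first page is $\bigoplus_pC(p)\otimes\tilde H_{i-\dim p}(D^p)$. Now use the long exact sequence of the cone. ∎

Define the *tautological $P$-complex* $L(P)$ by induction on dimension. If $\dim p=0$, put $L(p)=\mathbb Z$, with augmentation the identity. If $\dim p=j>0$, let $L(p)$ be the group of reduced $(j-1)$-cycles of $L(P_{<p})$, with $\partial$ the inclusion. Downward closed subposets give subcomplexes. By construction:

$(*)$ Every reduced cycle of degree $\dim p-1$ in $L(P_{\le p})$ bounds in $L(P_{\le p})$.

Let $Z$ be a $Q$-complex and $\gamma:Q\to P$ an order-preserving map. A chain map $Z\to L(P)$ is *carried by $\gamma$* if it preserves augmentations and sends each $Z(x)$ into $L(P_{\le\gamma(x)})$.

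**Lemma 3.2.** If $\dim\gamma(x)=\dim x$ for all $x$, there is a chain map carried by $\gamma$. If $\dim\gamma(x)=\dim x+1$ for all $x$, any two chain maps carried by $\gamma$ are homotopic.

*Proof.* Construct the map or homotopy on bases of the $Z(x)$, by induction on $\dim x$. Each obstruction is a reduced cycle of degree $\dim\gamma(x)-1$ in $L(P_{\le\gamma(x)})$, so $(*)$ applies. ∎

Using $L(P)$ in place of the order complex avoids losing $s$ degrees at each step of the induction below.

### 3.2. Affine isotropic subspaces

A *configuration* $(V,A,B,e)$ consists of a module $V\cong V_g$, free summands $B\subset A$ of ranks $b$ and $a$, and a vector $e\in A$. We require that a basis of $B$ together with $e$ extends to a basis of $A$. None of these need be isotropic. Put
$$\rho=2g-a-b.$$

Let $\mathcal O(V,A,B,e)$ be the set of free isotropic submodules $W\subset B^\perp$ that are independent of $A$ and have a basis containing a vector $v$ with $h(e,v)=1$. Put $\dim W=\operatorname{rank}W-1$. Write $W<W'$ if $W\subset W'$ and $\dim W<\dim W'$.

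**Lemma 3.3.** If $t\geq 0$ and $\rho\ge2t+2s+2$, some element of $\mathcal O(V,A,B,e)$ has a basis $v_0,\dots,v_t$ with $h(e,v_i)=1$ for all $i$.

*Proof.* Let $t=0$. The summand $A^\perp$ is stably free of rank $2g-a\ge s$, hence free. By (K) it contains a vector $\delta$ independent of $B\oplus eR$.

Since $a>b$, we have $g\ge s+b+2$. By (T), $B$, $e$ and $\delta$ lie in the span of $b+2$ pairs of a hyperbolic basis. In this span choose $v\in B^\perp$ with $h(e,v)=h(\delta,v)=1$. Add a vector from one further hyperbolic plane to arrange $q(v)=0$. The functional $h(\delta,-)$ vanishes on $A$, so $v$ is independent of $A$.

For general $t$, suppose $W=\langle v_0,\dots,v_{j-1}\rangle$ has been found. Apply the case $t=0$ to $(V,A\oplus W,B\oplus W,e)$, whose invariant is $\rho-2j$. ∎

**Proposition 3.4.** If $\rho\ge2d+4s+4$, then $L(\mathcal O(V,A,B,e))$ is $d$-acyclic.

*Proof.* We use induction on $d$, for all configurations at once. The case $d=-1$ follows from Lemma 3.3. Let $d\ge0$, so that only $\tilde H_d$ is in question. Abbreviate $\mathcal O(A')=\mathcal O(V,A',B,e)$.

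*Step 1: making cycles independent of one more vector.* Take $v_0,\dots,v_t$ from Lemma 3.3 with $t=d+s+1$, and put $\Pi=v_0+\langle v_i-v_0\rangle$. Let $N$ be the complex of subsets $w\subset\Pi$ that are independent of $A$. By (K), applied in $V/A$, it is $d$-acyclic. Form
$$\bigoplus L(W)\otimes C(w)\ \subset\ L(\mathcal O(A))\otimes C_*(N),$$
summed over the pairs for which $A$, $W$ and $w$ are independent.

The fibre over $W$ is $(d-\dim W-1)$-acyclic by (K). The fibre over $w$ is $L(\mathcal O(A\oplus\langle w\rangle))$, with invariant $\rho-|w|$. For $|w|\ge2$ it is $(d-|w|+1)$-acyclic by induction.

By Lemma 3.1, $\tilde H_d(L(\mathcal O(A)))$ is generated by the images of the maps
$$\tilde H_d(L(\mathcal O(A\oplus e'R)))\longrightarrow\tilde H_d(L(\mathcal O(A))),\qquad e'\in\Pi.\tag{1}$$
Fix $e'$, and note that $e'R\in\mathcal O(A)$. We show that (1) is zero.

*Step 2: adding transverse directions.* For $W\in\mathcal O(A\oplus e'R)$ of dimension $j$, put
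$$\mathcal O_W=\mathcal O(V,\ A\oplus e'R\oplus W,\ B\oplus eR\oplus W,\ e').$$
Let $v$ be a basis vector of $W$ with $h(e,v)=1$. Then $H=\langle e,v\rangle$ is a hyperbolic plane, and $H^\perp\cong V_{g-1}$ by (T).

Both summands in the definition of $\mathcal O_W$ contain $H$. Projecting these summands and $e'$ to $H^\perp$ gives a configuration with the same poset $\mathcal O_W$. Its invariant is
$$2(g-1)-(a+j)-(b+j)=\rho-2(j+1).$$
By induction $L(\mathcal O_W)$ is $(d-j-1)$-acyclic. Lemma 3.1(a) shows that
$$\pi:\ Z=\bigoplus_W\bigoplus_{W'\in\mathcal O_W}L(W)\otimes L(W')\longrightarrow L(\mathcal O(A\oplus e'R))$$
is onto on $\tilde H_d$.

*Step 3: contracting.* For a pair $(W,W')$ of dimensions $j$ and $i$, put
$$Y=(W\oplus W')\cap e'^\perp.$$
Choose a basis $u_0,\dots,u_i$ of $W'$ with $h(e',u_0)=1$ and $h(e',u_k)=0$ for $k>0$. A basis of $Y$ consists of $u_1,\dots,u_i$ and the vectors $v-u_0h(e',v)$, where $v$ runs through a basis of $W$. Since $W'\perp e$, the module $Y$ lies in $\mathcal O(A)$ and has dimension $i+j$. Both $W\oplus W'$ and $Y\oplus e'R$ lie in $\mathcal O(A)$ and have dimension $i+j+1$. All three modules are order-preserving functions of $(W,W')$.

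By Lemma 3.2 there is a chain map $\phi:Z\to L(\mathcal O(A))$ carried by $Y$. Both $\pi$ and $\phi$ are carried by $W\oplus W'$. Both $\phi$ and the constant map to $e'R$ are carried by $Y\oplus e'R$. Thus $\pi$ is homotopic to a constant map in $L(\mathcal O(A))$, and (1) is zero. ∎

### 3.3. Return to frames

Let $B\subset A\subset V$ be free summands such that a basis of $B$ extends to one of $A$, and define $\rho$ as before. Let $I(A,B)$ be the complex of finite subsets of $B^\perp$ that have isotropic span and are independent of $A$.

**Proposition 3.5.** The complex $I(A,B)$ is $d$-acyclic if $a>b$ and $\rho\ge2d+6s+2$. It is also $d$-acyclic if $A=B$ and $\rho\ge2d+6s+3$.

*Proof.* Suppose $a>b$, and choose $e$ to make a configuration. For $0\le k\le s$ define
$$Y_k=\bigoplus L(W_1)\otimes\dots\otimes L(W_k),\qquad Z_k=\bigoplus C(\sigma)\otimes L(W_1)\otimes\dots\otimes L(W_k).$$
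Here $W_i\in\mathcal O(V,A,B,e)$, and $\sigma$ is a nonempty simplex of $I(A,B)$. We require the entries of each tuple to be jointly independent of $A$ and their total span $\Sigma$ to be isotropic. Thus $Y_0=\mathbb Z$ and $Z_0=C_*(I(A,B))$.

The projections $Y_{k+1}\to Y_k$ and $Z_{k+1}\to Z_k$ have fibres $L(\mathcal O(V,A\oplus\Sigma,B\oplus\Sigma,e))$. Over a tuple of total dimension $p$, the rank of $\Sigma$ is $p+k$ in the first case and $p+k+1$ in the second. For $k<s$, Proposition 3.4 shows that these fibres are $(d-p)$-acyclic and $(d-p-1)$-acyclic respectively. By Lemma 3.1, $Y_s$ is $d$-acyclic and $Z_s\to Z_0$ is onto on reduced homology through degree $d$.

Let $K(\Sigma)\subset I(A,B)$ be the complex of unimodular subsets of $\Sigma$. By (K) it is $(p-1)$-acyclic for a $p$-dimensional tuple of $Y_s$, and $p$-acyclic for one of $Z_s$. The acyclic carrier argument therefore gives a chain map $Y_s\to Z_0$ carried by $K(\Sigma)$. It also gives a homotopy between the composite $Z_s\to Y_s\to Z_0$ and the projection $Z_s\to Z_0$. Hence $Z_0$ is $d$-acyclic.

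Now suppose $A=B$. Pair the simplices $\sigma$ of $I(A,A)$ with the finite sets $w\subset V$ for which $A$, $\sigma$ and $w$ are independent. By (K), the complex of all $w$ independent of $A$ is $d$-acyclic, and the fibre over $\sigma$ is $(d-|\sigma|)$-acyclic. The fibre over $w$ is $I(A\oplus\langle w\rangle,A)$, which is $(d-|w|+1)$-acyclic by the first case. Lemma 3.1 finishes the proof. ∎

*Proof of Proposition 2.1 in the unitary case, and of Theorem D.* The link of $\sigma$ in $I(0,0)$ is $I(\langle\sigma\rangle,\langle\sigma\rangle)$, so it is $(n-|\sigma|-3s-2)$-acyclic. By (T), $I(0,0)$ and $J_n$ have the same simplices with at most $n-s$ vertices. This proves Proposition 2.1.

The proof of Proposition 3.5 applies unchanged with ordered sequences in $I(A,B)$ and $K(\Sigma)$. Thus $\mathcal{IU}(R^{2n})$ is $(n-3s-2)$-acyclic. It is simply connected for $n\ge s+4$ by [MK1, MK2], so the Hurewicz theorem gives Theorem D. ∎

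## 4. The triangular filtration

We now treat the linear and unitary cases together. Fix a countably infinite set $\Omega$ of *colours*. Let $\mathcal B_n=\mathcal B_n(\Omega)$ be the nerve of the groupoid whose objects are the $n$-element subsets $T\subset\Omega$ and whose morphisms are the isomorphisms $V_T\to V_{T'}$. It is a model for $BG_n$.

The *support* of a simplex is the union of its objects. Two simplices of the same dimension with disjoint supports have a direct sum. A colour $i$ is *isolated* in $x$ if $x$ has the constant simplex at $\{i\}$ as a direct summand.

For colours $i\ne j$ there is a root subgroup of $\mathrm{Aut}(V_{\{i,j\}})$ consisting of the elementary transformations $x_{ij}(r):e_j\mapsto e_j+e_ir$. In the unitary case we also use the root subgroup that fixes $e_i,e_j$, sends $f_j$ to $f_j+e_ir$, and changes $f_i$ by the corresponding multiple of $e_j$. Denote these subgroups by $X_\alpha\cong R$. Call the root $\alpha$ an *edge* of $x$ if $x$ has a simplex of $BX_\alpha$ as a direct summand.

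Let $\partial\mathcal B_n$ be the subcomplex of simplices having an isolated colour. Let $\partial^+\mathcal B_n$ be the subcomplex of those having an isolated colour or an edge.

In §§4–5, $\Bbbk$ denotes $\mathbb Z[\frac12]$, or $\mathbb Z$ if $R$ has enough units. In either case the coinvariants of $\Bbbk\otimes R$ under left multiplication by $R^\times$ vanish, and so do those under right multiplication.

**Proposition 4.1.**

(a) $H_d(\mathcal B_n,\partial\mathcal B_n;\Bbbk)=0$ for $d<n-c$.

(b) $H_d(\mathcal B_n,\partial^+\mathcal B_n;\mathbb Z)=0$ for $d<\frac23(n-c)$.

We use a standard form of the nerve lemma. For a nonempty $G$-set $E$, let $\Delta E$ be the contractible simplicial set of tuples in $E$. Let $(E_v)$ be a $G$-invariant family of subsets with nerve $N$. The Mayer–Vietoris double complex gives an equivariant zigzag of quasi-isomorphisms
$$C_*\Big(\Delta E,\bigcup_v\Delta E_v\Big)\simeq C^+(N).\tag{2}$$
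Here $C^+(N)$ is the augmented chain complex, with the simplices having $p$ vertices placed in degree $p$.

Let $E_n$ be the free $G_n$-set of pairs $(T,g)$, with $T\subset\Omega$ of size $n$ and $g:V_T\to V_n$ an isomorphism. Then $\mathcal B_n=\Delta E_n/G_n$.

*Proof of Proposition 4.1.* Put $\Theta=R^\times$ for (a) and $\Theta=\{1\}$ for (b). Call a set $K$ of colours *triangular* for $x$ if it is contained in every object of $x$ and can be ordered so that every arrow $g$ of $x$ satisfies
$$ge_i\in e_i\Theta+\sum_{j\in K,\ j<i}e_jR\qquad(i\in K).$$
A union of two triangular sets is triangular: concatenate the orders and delete repetitions. So there is a largest triangular set $K(x)$. It can only grow on passing to a face. It contains all isolated colours and the colours of all edges.

*Step 1: simplices with $K(x)=\varnothing$.* Let $\partial'\mathcal B_m$ consist of the simplices with $K(x)\neq\varnothing$, and let $\partial'\Delta E_m$ be its preimage. This preimage is the union of the $\Delta E_{(i,\ell)}$, where
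$$E_{(i,\ell)}=\{(T,g):i\in T,\ g(e_i)\Theta=\ell\}.$$

Let $J_m^\Omega$ be the complex of simplices of $J_m$ whose vertices have been given distinct colours. The nerve of the family $(E_{(i,\ell)})$ is a retract of $J_m^\Omega$, by choosing a vector in each orbit $\ell$.

The preimage of a closed simplex $\sigma$ under $J_m^\Omega\to J_m$ is a chessboard complex, which is $(|\sigma|-2)$-connected by (M). Proposition 2.1 and Quillen's fibre theorem, in the homological form [MK1, Theorem 3.5], show that $J_m^\Omega$ is $(m-c-2)$-acyclic. By (2),
$$H_d(\Delta E_m,\partial'\Delta E_m)=0\quad\text{for }d<m-c.\tag{3}$$

*Step 2: the layers.* Filter the relative chain complex in (a) or (b) by $|K(x)|$. The associated graded complex has one summand for each finite set $K$. Put $k=|K|$ and $m=n-k$, and let $\mathcal B_K$ be the subcomplex on which $K$ is triangular.

An arrow $g$ of $\mathcal B_K$ preserves $e_K=\langle e_i:i\in K\rangle$. It induces an isomorphism $\pi(g)$ on $V_T/e_K$ in the linear case, and on $e_K^\perp/e_K$ in the unitary case. This defines $\pi:\mathcal B_K\to\mathcal B_m(\Omega\setminus K)$.

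We have $K(x)\ne K$ exactly when $\pi(x)\in\partial'\mathcal B_m$. Indeed, if $K(x)\neq K$, the first element of $K(x)\setminus K$ in a triangular order is triangular for $\pi(x)$. Conversely, a colour triangular for $\pi(x)$ can be appended to the order on $K$.

Let $X\subset B\mathrm{Aut}(V_K\oplus V_m)$ consist of the simplices for which $K$ is triangular and $\pi$ is trivial. The group $G_m$ acts on $X$ by conjugation, and
$$(\Delta E_m\times X)/G_m\cong\mathcal B_K.$$
This isomorphism sends $((g_j),(u_j))$ to the simplex with arrows $(1\oplus g_j)^{-1}u_j(1\oplus g_{j-1})$.

Define $\partial X$ and $\partial^+X$ using isolated colours and edges inside $K$. In case (a) the summand for $K$ has homology
$$H_*\big(G_m;\ C_*(\Delta E_m,\partial'\Delta E_m)\otimes C_*(X,\partial X;\Bbbk)\big),$$
and similarly in case (b). By (3) it suffices to prove
$$H_d(X,\partial X;\Bbbk)=0\ \text{ for }d<k,\qquad H_d(X,\partial^+X;\mathbb Z)=0\ \text{ for }d<\tfrac23k,\tag{4}$$
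in the respective cases.

*Step 3: matrix patterns.* Write the arrows of $X$ as block matrices. The indices are $K\sqcup\{0\}$ in the linear case and $K\sqcup\{0\}\sqcup K'$ in the unitary case. Here $i$ stands for $e_iR$, $i'$ for $f_iR$, and $0=0'$ for $V_m$.

The group generated by the arrows of a simplex is block upper triangular for an order $i_1<\dots<i_k<0<i_k'<\dots<i_1'$, with the primed indices omitted in the linear case. The *pattern* $\prec$ of the simplex is the transitive closure of the set of pairs $a\neq b$ for which $g_{ab}\ne0$ for some $g$ in this group. It is a strict partial order. In the unitary case it is invariant under $(a,b)\mapsto(b',a')$, because $g^{-1}$ is the adjoint of $g$.

For a pattern $\prec$, let $\Gamma=\Theta^K\ltimes U$ be the group of automorphisms with $g_{ii}\in\Theta$ for $i\in K$, with $g_{00}=1$, and with off-diagonal blocks supported in $\prec$. Here $U$ is the unipotent part. Let $\alpha$ run through the covering pairs of $\prec$, taken up to the above symmetry. Let $\Gamma_\alpha$ be the subgroup on which the block $g_\alpha$ vanishes. Every smaller pattern omits a covering pair, so a simplex of $B\Gamma$ has pattern exactly $\prec$ if and only if it lies in no $B\Gamma_\alpha$.

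Since $\alpha$ is a covering pair, $g\mapsto g_\alpha$ is a homomorphism from $U$ onto an abelian group $A_\alpha$. We claim that $U\to\prod_\alpha A_\alpha$ is onto. It is enough to realise each value of one $g_\alpha$ with all the others zero.

* For $\alpha=(i,j)$ or $(i,j')$ with $i\ne j$ in $K$, use $X_\alpha$. Here $A_\alpha=R$.
* For $\alpha=(i,0)$, use an elementary block matrix, or an Eichler transformation in the unitary case. The extra entry $(i,i')$ of the latter is not a covering pair, since $i\prec0\prec i'$.
* For $\alpha=(i,i')$, there is no $j\in K\sqcup\{0\}$ with both $j\prec i'$ and $j'\prec i'$, since that would give $i\prec j\prec i'$. For $g\in U$ we therefore have $0=q(gf_i)=q(e_ig_\alpha+f_i)$. So $f_i\mapsto f_i+e_ig_\alpha$ defines an isometry.

The nerve of the family of cosets of the $\Gamma_\alpha$ is thus the join of the sets $A_\alpha$. Suppose there are $r$ pairs $\alpha$. By (2),
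$$H_d\Big(B\Gamma,\bigcup_\alpha B\Gamma_\alpha\Big)\cong H_{d-r}\Big(\Gamma;\bigotimes_\alpha\tilde{\mathbb Z}[A_\alpha]\Big),\tag{5}$$
where $\tilde{\mathbb Z}[A_\alpha]$ is the augmentation ideal. This vanishes for $d<r$. For $d=r$ it equals $(\bigotimes_\alpha A_\alpha)_{\Theta^K}$, because $U$ acts through independent translations.

*Step 4: counting.* Form a graph on $K\sqcup\{0\}$ with one edge for each $\alpha$, forgetting primes. Loops and multiple edges are allowed. The group $\Gamma$ is the product of the corresponding groups for the connected components, and (5) applies to each factor.

Filter the chain complexes in (4) by the size of the pattern. The summand for $\prec$ is the relative chain complex of a product of pairs, one for each component. Consider a component containing $l$ vertices of $K$.

In case (a) we claim that its pair has no $\Bbbk$-homology below degree $l$.

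* If the component contains $0$ or a cycle, it has at least $l$ edges, and (5) applies.
* If it is a single vertex of $K$ without edges, dividing by $\partial X$ makes its pair $(B\Theta,*)$. This has no homology in degree 0.
* Otherwise it is a tree with $l-1\ge1$ edges. By (5), the only group to check is $(\Bbbk\otimes R^{\otimes(l-1)})_{\Theta^l}$. The copy of $\Theta=R^\times$ at a leaf acts on exactly one tensor factor, through all left or all right multiplications by units. These coinvariants vanish.

In case (b), the summand is zero if some component is a single vertex of $K$ without edges, or consists of two vertices of $K$ and one edge. Indeed, all simplices with such a pattern lie in $\partial^+X$. For the remaining patterns no simplex lies in $\partial^+X$, and every component has at least $\frac23l$ edges.

The Künneth theorem now gives (4). ∎

## 5. Proof of Theorem A

By Proposition 4.1(a), it suffices to embed $H_*(G_n,G_{n-1};\Bbbk)$ in $H_*(\mathcal B_n,\partial\mathcal B_n;\Bbbk)$.

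Put $x_i=(e_i,e_i^*)$ in the linear case and $x_i=(e_i,f_i)$ in the unitary case. For $0\le p\le n$, let $\mathcal W_{n,p}$ be the free $\Bbbk$-module on the orbit of $(x_1,\dots,x_p)$, which is $G_n/G_{n-p}$. The alternating sum of omissions makes $\mathcal W_n$ a chain complex.

Let $\Phi_n=C_*(G_n;\mathcal W_n)$, filtered by $p$. By Shapiro's lemma, $F_1\Phi_n$ computes $H_*(G_n,G_{n-1};\Bbbk)$. Block sum and concatenation give filtered products $\Phi_m\otimes\Phi_n\to\Phi_{m+n}$.

The boundary of $(x_1,x_2)$ in $F_1\Phi_2$ represents the class of the transposition in $H_1(G_2,G_1;\Bbbk)$. The transposition is a product of elementary matrices and $\mathrm{diag}(-1,1)$. The additive map $r\mapsto[x_{12}(r)]$ is invariant under multiplication by units, so it vanishes over $\Bbbk$. Hence the class of the transposition is zero, and there is a cycle
$$u\in(x_1,x_2)+F_1\Phi_2.$$

Consider the filtered chain map
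$$\bigoplus_{0\le2j\le n}F_1\Phi_{n-2j}[2j]\longrightarrow\Phi_n,\qquad y\longmapsto yu^j.$$
On the homology of the $p$-th graded piece it is the identity of $H_*(G_{n-p};\Bbbk)$, up to sign. It is therefore a quasi-isomorphism. In particular $F_1\Phi_n\to\Phi_n$ is injective on homology.

Apply (2) to the subsets $\{(T,g):i\in T,\ gx_i=x\}$ of $E_n$. This gives
$$H_*(\mathcal B_n,\partial\mathcal B_n;\Bbbk)=H_*(G_n;\mathcal W_n^\Omega).$$
Here $\Omega$ is totally ordered, and a generator of $\mathcal W^\Omega_{n,p}$ is a generator of $\mathcal W_{n,p}$ together with colours $i_1<\dots<i_p$.

Choosing one colour and then forgetting colours gives equivariant chain maps $F_1\mathcal W_n\to\mathcal W_n^\Omega\to\mathcal W_n$. Their composite is the inclusion, so the first map is injective on $H_*(G_n;-)$. ∎

## 6. Proof of Theorem B

In this section chains are normalised and have $\mathbb F_2$ coefficients. Direct sum and the shuffle map give a strictly associative and commutative product on chains with disjoint supports. It descends to $N_n(\Omega)=C_*(\mathcal B_n,\partial\mathcal B_n)$.

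**Lemma 6.1.** Let $y$ and $z$ be 1-cycles of root subgroups on disjoint pairs of colours. Then $yz$ is a boundary in $N_4(\Omega)$, for any infinite $\Omega$ containing those colours.

*Proof.* The transposition of $V_{\{1,2\}}$ is the composite of the relabellings
$$\{1,2\}\to\{1,3\}\to\{2,3\}\to\{1,2\},$$
each of which fixes the colour common to its source and target. So its class in $H_1(N_2)$ is zero. Up to $\mathrm{diag}(-1,1)$ the transposition equals $x_{12}(1)x_{21}(-1)x_{12}(1)$, a product of three conjugates of $x_{12}(1)$. Hence $[x_{12}(1)]=0$ in $H_1(N_2)$.

For commuting elements $g,g'$, write $\{g,g'\}$ for their Pontryagin product in $H_2$. After conjugating and renaming colours, $yz$ has class $\{x_{13}(r),x_{24}(r')\}$. Conjugate $\{x_{23}(1),x_{24}(r')\}$ by $x_{12}(r)$ and expand bilinearly. This gives
$$\{x_{13}(r),x_{24}(r')\}=\{x_{23}(1),x_{14}(rr')\}+\{x_{13}(r),x_{14}(rr')\}.$$
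In $H_2(N_4)$, the first term on the right is a product with the zero class $[x_{23}(1)]$. In the second term the colour 2 is isolated. ∎

**Proposition 6.2.** $H_d(N_n(\Omega))=0$ for $d<\frac23(n-c)-\frac13$.

*Proof.* Every cycle has finite support. It therefore suffices to show that $N_n(\Omega_0)\to N_n(\Omega)$ is zero on $H_d$ whenever $\Omega_0$ and $\Omega\setminus\Omega_0$ are both infinite.

For each root $\alpha$ with colours in $\Omega_0$, choose cycles representing a homogeneous basis of $\tilde H_*(X_\alpha)$. For each unordered pair $y,z$ of chosen 1-cycles on disjoint colours, introduce a symbol $\omega_{yz}$. It has rank 4 and degree 3, and its support is these four colours.

Let $\hat N_n$ be spanned by the expressions $\omega_1\cdots\omega_i\,x$ of total rank $n$ with disjoint supports, where $x$ is a basis element of $N_{n-4i}(\Omega_0)$. The symbols commute, and the differential is extended by $\partial\omega_{yz}=yz$.

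Assign pairwise disjoint infinite subsets of $\Omega\setminus\Omega_0$ to the four-element subsets of $\Omega_0$. By Lemma 6.1, $yz$ bounds a chain using only its own four colours and those assigned to them. Substituting these chains for the symbols factors the inclusion as
$$N_n(\Omega_0)\longrightarrow\hat N_n\longrightarrow N_n(\Omega).$$
It remains to show that $H_d(\hat N_n)=0$ in the stated range.

To a generator attach the set $D$ of roots that occur in its symbols or are edges of $x$. These roots have disjoint colours, and the differential can only enlarge $D$. Filter by $j=|D|$. By the Eilenberg–Zilber theorem, the summand for $D$ is quasi-isomorphic to
$$M_D\otimes C_*(\mathcal B_{n-2j},\partial^+\mathcal B_{n-2j}).$$
The second factor uses the colours of $\Omega_0$ not occurring in $D$. The complex $M_D$ is spanned by products of symbols and chosen cycles in which each root of $D$ occurs once.

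Now $M_D$ splits according to which cycle is chosen at each root. If $t$ of these cycles have degree one, the corresponding summand is a shifted augmented chain complex of the matchings on $t$ points. A matching with $i$ pairs sits in degree at least $t+2(j-t)+i$. By (M), homology occurs only for $i\ge(t-1)/3$. Since $t\le j$, it occurs only in degrees at least $(4j-1)/3$.

Adding the bound $\frac23(n-2j-c)$ from Proposition 4.1(b) proves the claim. ∎

We use the following known case [KMP, Theorem C], in the corrected form [Wa, Theorem 1.5]:
$$H_d(\mathrm{GL}_k(\mathbb Z),\mathrm{GL}_{k-1}(\mathbb Z);\mathbb F_2)=0\quad\text{for }d<\tfrac23(k-1).\tag{6}$$

Let $\mathcal B_k^{\mathbb Z}$ be the construction of §4 for $\mathrm{GL}_k(\mathbb Z)$. It maps to $\mathcal B_k$, through the hyperbolic map in the unitary case. Let $\sigma_i$ denote the vertex $\{i\}$.

For $\Omega'\supset\Omega$, let $M_n(\Omega')$ be spanned by the tensors $a\otimes x$ with disjoint supports, where $a$ is a simplex of $\mathcal B^{\mathbb Z}_k(\Omega')$, $x$ is a simplex of $\mathcal B_m(\Omega)$, and $k+m=n$. Impose the relations $a\sigma_i\otimes x=a\otimes\sigma_ix$. There are chain maps
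$$C_*(\mathcal B_n(\Omega))\xrightarrow{\ x\mapsto1\otimes x\ }M_n(\Omega')\xrightarrow{\ a\otimes x\mapsto ax\ }C_*(\mathcal B_n(\Omega')),\tag{7}$$
whose composite is a quasi-isomorphism.

The tensors of nondegenerate simplices in which $x$ has no isolated colour form a basis of $M_n(\Omega')$. Filter by the rank $m$ of $x$. The graded piece includes into $C_*(\mathcal B^{\mathbb Z}_k(\Omega'))\otimes N_m(\Omega)$. This inclusion is a quasi-isomorphism: filter by the degree of $x$, and note that deleting finitely many colours does not change the homotopy type of $\mathcal B_k^{\mathbb Z}$.

Take $\Omega'=\Omega\sqcup\{*\}$ and consider multiplication
$$\sigma_*:M_{n-1}(\Omega)\to M_n(\Omega').$$
Its cone is filtered, with first page
$$\bigoplus_{k+m=n}H_*(\mathrm{GL}_k(\mathbb Z),\mathrm{GL}_{k-1}(\mathbb Z))\otimes H_*(N_m),$$
where the first factor is $\mathbb F_2$ for $k=0$. By (6) and Proposition 6.2, this vanishes in degrees $d<\frac23(n-c)-1$.

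On homology, both maps in (7) commute with stabilisation. This is clear for the second. For the first, let $z$ be a cycle and $i\in\Omega$ a colour outside its support. Then $\sigma_*\otimes z$ is homologous to $\sigma_i\otimes z=1\otimes\sigma_iz$.

So $H_d(G_{n-1})\to H_d(G_n)$ is a retract of the map induced by $\sigma_*$. Consequently
$$H_d(G_n,G_{n-1};\mathbb F_2)=0\quad\text{for }d<\tfrac23(n-c)-1.$$
For $d<\frac23(n-c)-2$, the group $H_d(G_n,G_{n-1};\mathbb Z)$ therefore has no 2-torsion. By Theorem A it vanishes after inverting 2, so it is zero. ∎

## 7. Proof of Theorem C

Coefficients remain $\mathbb F_2$. Block sum makes $\mathcal A_R=\bigoplus_nC_*(G_n)$ a differential graded algebra, bigraded by rank and degree. The stabilisation class $\sigma$ has bidegree $(1,0)$. Let $\mathcal A_{\mathbb Z}$, $\mathcal A_2$ and $\mathcal S$ be the corresponding algebras for $\mathrm{GL}_n(\mathbb Z)$, $\mathrm{GL}_n(\mathbb F_2)$ and $\mathrm{Sp}_{2n}(\mathbb F_2)$. Reduction and the hyperbolic map give maps $\mathcal A_{\mathbb Z}\to\mathcal A_2\to\mathcal S$. The hypothesis on $R$ factors their composite through $\mathcal A_R$.

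For each such algebra $\mathcal A$, let $\mathrm{Bar}(\mathcal A)$ be its reduced bar complex, with homology $\mathrm{Tor}_{n,d}(\mathcal A)$. Its dual is an algebra under concatenation, with cohomology $\mathrm{Ext}^{n,d}(\mathcal A)$. Since block sum is symmetric monoidal, $\mathrm{Tor}(\mathcal A)$ is naturally a bialgebra [RW, §1].

Charney [Ch] proved that the split building of $\mathrm{GL}_n$ over a principal ideal domain is $(n-2)$-spherical. As in [KMP, §2.2], this gives
$$\mathrm{Tor}_{n,d}(\mathcal A_{\mathbb Z})=\mathrm{Tor}_{n,d}(\mathcal A_2)=0\quad\text{for }d<n.\tag{8}$$

**Lemma 7.1.** $\mathrm{Tor}_{n,d}(\mathcal S)=0$ for $d<n$, and $\mathrm{Ext}^{n,n}(\mathcal S)\to\mathrm{Ext}^{n,n}(\mathcal A_2)$ is injective.

*Proof.* Let $\mathcal N=\mathbb F_2\otimes^{\mathbb L}_{\mathcal A_2}\mathcal S$, computed by the bar complex. Its terms in rank $n$ are the shifted chain complexes of the subgroups $\mathrm{GL}_{n_1}\times\dots\times\mathrm{GL}_{n_p}\times\mathrm{Sp}_{2m}$ of $\mathrm{Sp}_{2n}(\mathbb F_2)$. By Shapiro's lemma,
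$$H_*(\mathcal N(n))=H_*(\mathrm{Sp}_{2n}(\mathbb F_2);C^+(\mathrm{Opp}_n)).$$
Here $\mathrm{Opp}_n$ is the poset of pairs of nonzero isotropic subspaces that are perfectly paired by $h$. This opposition complex is $(n-1)$-spherical [LR, vH]. So $\mathcal N(n)$ has no homology below degree $n$.

The natural map
$$\mathrm{Bar}(\mathcal A_2)\simeq\mathcal N\otimes^{\mathbb L}_{\mathcal S}\mathbb F_2\longrightarrow\mathrm{Bar}(\mathcal S)$$
has fibre filtered by the complexes $\mathcal N(j)\otimes\mathrm{Bar}(\mathcal S)(n-j)$ with $j\ge1$. By induction on $n$, this fibre has no homology below degree $n$. The map is therefore onto on homology in degrees at most $n$. Now use (8). ∎

**Lemma 7.2.** There is a primitive class $Q\in\mathrm{Ext}^{3,3}(\mathcal S)$ with $Q^2=0$, and a class $\xi\in\mathrm{Tor}_{3,3}(\mathcal A_{\mathbb Z})$ with $Q(\xi)=1$.

*Proof.* The sign characters of $\mathrm{Sp}_2(\mathbb F_2)=\Sigma_3$ and $\mathrm{Sp}_4(\mathbb F_2)=\Sigma_6$ are both nonzero on transvections. Hence
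$$\mathrm{Tor}_{2,2}(\mathcal S)=H_1(\mathrm{Sp}_4,\mathrm{Sp}_2\times\mathrm{Sp}_2)=0.$$
Together with Lemma 7.1, this shows that every class in $\mathrm{Ext}^{3,3}(\mathcal S)$ vanishes on products of classes of positive rank. That is, every such class is primitive.

The sums of the sign characters on $\mathrm{Sp}_4\times\mathrm{Sp}_2$ and on $\mathrm{Sp}_2\times\mathrm{Sp}_4$ agree on $(\mathrm{Sp}_2)^3$. Together they define a bar cocycle of bidegree $(3,3)$. Let $Q$ be its class.

The image of $x_{12}(1)$ in $\mathrm{Sp}_4(\mathbb F_2)$ is a product of three transvections, so it has nontrivial sign. In $\mathrm{GL}_3(\mathbb Z)$ it is a commutator, so it bounds a 2-chain $y$. Then $\xi=[x_{12}(1)\,|\,\sigma]+[y]$ is a bar cycle with $Q(\xi)=1$.

Let $\chi$ be the sign character of $\mathrm{GL}_2(\mathbb F_2)$. In $\mathrm{Ext}(\mathcal A_2)$ put $a=[1]$, of bidegree $(1,1)$, and $b=[\chi]$, of bidegree $(2,2)$. The class $Q$ restricts to $ab+ba$, which is nonzero by the previous paragraph. The relations
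$$a^2=0,\qquad b^2=aba\tag{9}$$
are those of the subalgebra $A(1)$ of the Steenrod algebra, found in this setting by Wang [Wa]. We include a derivation.

First, $a^2$ is the coboundary of the constant 0-cochain on $\mathrm{GL}_2$. Next, by [Wa, Theorems 2.1 and 2.2], there is a class in $H^2(\mathrm{GL}_4(\mathbb F_2))$ that restricts to zero on $\mathrm{GL}_3$ and to $\chi\otimes\chi$ on $\mathrm{GL}_2\times\mathrm{GL}_2$. Correct a representative by words of length two, so that its bar coboundary is $[\chi|\chi]$ plus words of length three. The latter are given by 1-cocycles of $\mathrm{GL}_2$, so they are combinations of $baa$, $aba$ and $aab$. Thus $b^2\in\{0,aba\}$.

The square of $[\sigma]\in\mathrm{Tor}_{1,1}$ is the class of the transposition. This can be checked for braid groups, where $\mathrm{Tor}=H_*(\Omega S^2)$. So the coproduct of $b$ is $b\otimes1+a\otimes a+1\otimes b$. The coproduct of $b^2$ then contains $(ab+ba)\otimes a\ne0$, which proves (9).

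From $b\cdot b^2=b^2\cdot b$ we get $baba=abab$. Hence
$$(ab+ba)^2=abab+ab^2a+ba^2b+baba=0.$$
By Lemma 7.1, $Q^2=0$. ∎

Choose a cocycle $\tau_1$ representing $Q$. Then choose bar cochains $\tau_j$ of $\mathcal S$, of bidegree $(3j,2j+1)$, with
$$\delta\tau_j=\sum_{0<i<j}\tau_i\tau_{j-i}.$$
The obstruction for $j=2$ is $Q^2=0$. For $j\ge3$ it lies in $\mathrm{Ext}^{3j,2j+2}(\mathcal S)$, which is zero by Lemma 7.1. Pull these cochains back to $\mathcal A_{\mathbb Z}$.

Let $v$ have bidegree $(3,2)$. For $\mathcal A=\mathcal A_{\mathbb Z}$ or $\mathcal S$, define the left differential graded module
$$P(\mathcal A)=\mathcal A\otimes\mathrm{Bar}(\mathcal A)\otimes\mathbb F_2[v].$$
Its differential is that of the bar resolution of $\mathbb F_2$, plus $\sum_j(\tau_j\cap-)\,v^j$. The cap product evaluates $\tau_j$ on final segments of a word. Filtering by powers of $v$ shows that $H_*(P(\mathcal A))=\mathbb F_2[v]$, and that $P(\mathcal A_{\mathbb Z})\to P(\mathcal S)$ is a quasi-isomorphism.

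Put $F=\mathbb F_2\otimes_{\mathcal A_{\mathbb Z}}P(\mathcal A_{\mathbb Z})$. The same filtration of $F$ has first page $\mathrm{Tor}(\mathcal A_{\mathbb Z})[v]$, with differential $v\theta$, where $\theta=Q\cap-$.

Since $Q$ is primitive, $\theta$ is a derivation, and $\theta\xi=1$. If $\theta x=0$, then $x=\theta(\xi x)$. So the second page is $\ker\theta$, concentrated in the coefficient of $v^0$. By (8),
$$H_{m,d'}(F)=0\quad\text{for }d'<m.\tag{10}$$

The quasi-isomorphism above factors as
$$P(\mathcal A_{\mathbb Z})\longrightarrow\mathcal A_R\otimes_{\mathcal A_{\mathbb Z}}P(\mathcal A_{\mathbb Z})\longrightarrow P(\mathcal S).$$
Take cones of left multiplication by $\sigma$. For every $j\ge1$, the class $v^j$ survives in the outer cones, because $\mathbb F_2[v]$ is zero in rank $3j-1$. The middle cone therefore has nonzero homology in bidegree $(3j,2j)$.

Filter the middle cone by the rank of its first factor. The first page is
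$$\Big(\bigoplus_nH_*(G_n,G_{n-1})\Big)\otimes H_{*,*}(F).$$
By (10) there are $n,d,m,d'$ with
$$H_d(G_n,G_{n-1})\ne0,\qquad n+m=3j,\qquad d+d'=2j,\qquad d'\ge m.$$
It follows that $d\le2j-m\le\frac23n$. Also $m\le2j$, so $n\ge j$. Since $j$ is arbitrary, Theorem C follows. ∎
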